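\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\cl}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[On the integral Chow groups of abelian schemes]
{On multiplication by $n$ in the integral Chow groups of abelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cA\to S$ be an abelian scheme of relative dimension $g$ over a smooth variety and let
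$\Gamma_n$ be the class of the graph of multiplication by $n$ in the Chow group of
$\cA\times_S\cA$ with \emph{integer} coefficients. We prove that there are classes $\gamma_j$ such that
$$
\Gamma_n=\sum_{0\le j<N}\binom nj\gamma_j\qquad\text{for all }n\in\Z,
$$
where $N$ depends only on $g$. This is a form of the theorem of Beauville and Deninger--Murre in which
no prime is inverted. We also prove that on an abelian variety over any field, push-forward along
multiplication by $m$ kills every $m$-torsion class and makes every class of positive dimension
divisible by $m$. Examples show that the binomial coefficients cannot be replaced by powers of $n$,
and that the divisibility statement fails for zero-cycles of degree zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth connected quasi-projective scheme over a field and let $\pi:\cA\to S$ be an
abelian scheme of relative dimension $g\ge1$, with zero-section $\epsilon$. For $n\in\Z$, write
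$[n]:\cA\to\cA$ for multiplication by $n$ and $\Gamma_n\in\CH^g(\cA\times_S\cA)$ for the class of its graph.
With rational coefficients, the dependence of $\Gamma_n$ on $n$ is described by the following
theorem (see \cite{Beauville} and \cite[Th.~3.1]{DM}).

\begin{theor}[Beauville, Deninger--Murre]\label{BDM}
There are classes $\pi_0,\dots,\pi_{2g}$ in $\CH^g(\cA\times_S\cA)\otimes\Q$ such that
$\Gamma_n=\sum_j n^j\pi_j$ for all $n\in\Z$. The space $\CH^*(\cA)\otimes\Q$ is the direct sum, for
$0\le j\le 2g$, of the subspaces on which every $[n]^*$ acts as $n^j$.
\end{theor}

The proof uses the Chern character of the Poincar\'e bundle, and so it gives no information on torsion
classes or on Chow groups modulo a prime. These are not controlled by cohomology. For instance,
$\CH^2(A)/p$ is infinite for every prime $p$ if $A$ is a very general principally polarised complex abelian
threefold \cite{Totaro}. The integral versions of Theorem \ref{BDM} which apply to all abelian
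schemes, recalled below, either invert the small primes or replace Chow groups by their \'etale analogues.

We address here the remaining problem, which is to describe the action of $[n]$ on the ordinary Chow groups
when no prime is inverted. Put
$$
N(g):=3^{g-1}(g+1)^2,\qquad c(g):=(g-1)!\cdot\lcm\big(1,2,\dots,g(g+2)\big).
$$

\begin{theor}\label{main}
\begin{itemize}
\item[\rm(a)] There are classes $\gamma_j\in\CH^g(\cA\times_S\cA)$, for $0\le j<N(g)$, such that
$\Gamma_n=\sum_j\binom nj\gamma_j$ for all $n\in\Z$.
\item[\rm(b)] Let $m\ge1$. If $n\equiv n'$ modulo $m\,c(g)$, then $\Gamma_n-\Gamma_{n'}$ is divisible by $m$.
\item[\rm(c)] Let $p$ be a prime, let $r\ge1$ and let $g=p^r-1$. There is an abelian scheme $\cA\to S$ as
above, over $\C$, such that $[n]^*$ and $[0]^*$ differ on $\CH^g(\cA)/p$ whenever $p^r\nmid n$.
\end{itemize}
\end{theor}

\begin{cor}\label{filt}
There is a filtration by subgroups
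$$\CH^*(\cA)=\Fil^0\supset\Fil^1\supset\dots\supset\Fil^{N(g)}=0$$
such that every $[n]^*$ preserves $\Fil^j$ and acts on $\Fil^j/\Fil^{j+1}$ as $n^j$.
If $z\in\CH^*(\cA)$ and $\epsilon^*z=0$, then $[m\,c(g)]^*z$ is divisible by $m$, and it vanishes if $mz=0$.
\end{cor}

By Theorem \ref{main} (c) with $r\ge2$, the formula of Theorem \ref{BDM} does not hold integrally, even if
more powers of $n$ are allowed. It also follows that for $g=p^r-1$, any constant which can replace $c(g)$ in
(b) is divisible by $p^{r-1}$.

For push-forwards on an abelian variety, we obtain statements in which the dimension does not appear at all.

\begin{theor}\label{push}
Let $A$ be an abelian variety over an arbitrary field $K$ and let $m\ge1$.
\begin{itemize}
\item[\rm(a)] If $z\in\CH_d(A)$ with $d\ge0$ and $mz=0$, then $[m]_*z=0$.
\item[\rm(b)] If $z\in\CH_d(A)$ with $d>0$, then $[m]_*z$ is divisible by $m$.
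\item[\rm(c)] For every prime $p$ and every $s\ge0$, one can choose $K$, $A$ and a class $z\in\CH_0(A)$ of degree
zero such that $[p^s]_*z$ is not divisible by $p$.
\end{itemize}
\end{theor}

Let $I\subset\CH_0(A)$ be the group of classes of degree zero. It is an ideal for the Pontryagin
product $*$. Bloch proved in \cite{Bloch} that $I^{*(g+1)}=0$, where $g=\dim A$, if $K$ is algebraically closed.
Over other fields, this only implies that $I^{*(g+1)}$ is a torsion group. Theorem \ref{main} (a) and (b) will be
deduced from the following consequence of the case $d=0$ of Theorem \ref{push} (a) and of its proof.

\begin{cor}\label{bloch}
Let $A$ be an abelian variety of dimension $g\ge 1$ over an arbitrary field $K$. Then $[(g-1)!]_*$ vanishes
on $I^{*(g+1)}$, and $z^{*3^{g-1}(g+1)}=0$ for every $z\in I$. If $K$ is finitely generated over its prime field,
the subgroup of $\CH_0(A)$ generated by the rational points is finitely generated.
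\end{cor}

Moonen and Polishchuk \cite{MP} constructed divided powers for the Pontryagin product on cycles of positive
dimension, as well as an integral Fourier transform for hyperelliptic Jacobians, whose expected properties hold up to
powers of $2$. Suh \cite{Suh} proved that the K\"unneth projectors in cohomology modulo $p$ are algebraic for
Jacobians, and for general abelian varieties if $p$ is large. Hasan, Hassan, Lin, Manivel, McBeath and Moonen
\cite{HHLMMM} obtained a version of Theorem \ref{BDM} after inverting $(2g+\dim S+1)!$, by means of Pappas's integral
Riemann--Roch theorem. Kahn \cite[Th.~1.7 and 1.10]{Kahn} lifted the $\pi_j$ to \'etale Chow groups, away from the characteristic,
over a separably closed field; over a general base he also inverts a factorial. Some denominators in the
Fourier transform are unavoidable, by the results of Beckmann and de Gaay Fortman \cite{BGF} and of Engel, de Gaay Fortman and
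Schreieder \cite{EGS}.

The earlier result closest to ours is due to Bishop and Zeng \cite[Th.~1.6]{BZ}. They show that translation by an
$m$-torsion section acts trivially on $\CH^*(\cA)[1/m]$, by covering the fibres with Jacobians. We shall see that
translation by \emph{any} section acts unipotently on $\CH^*(\cA)$ itself, with an exponent which depends
only on $g$ and on the codimension.

Our proofs rest on the principle that $[n]_*$ behaves like the $n$-th Adams operation of the Pontryagin ring.
For zero-cycles, we show that $([p]_*z-z^{*p})/p$ is a well-defined operation on rational equivalence classes,
so that $\CH_0(A)$ is a $\delta$-ring in the sense of Joyal \cite{Joyal}. The denominator $(g-1)!$ produced by the
Fourier transform in $K$-theory can then be removed by formal arguments, one prime at a time. For cycles
of positive dimension, we view $[p]$ as the restriction of the sum map $A^p\to A$ to the fixed locus of the cyclic permutation
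and we localise at this locus.

Section 2 collects what we need about specialisation of cycles, the Fourier--Mukai transform and Rost's
complexes. The results stated above are proved in Section 3.

\medskip
{\bf Notation and conventions.}
Schemes are separated and of finite type over a field. We write $Z_d(X)$ for the group of $d$-cycles on $X$
and $\CH_d(X)$ for its quotient by rational equivalence. The exterior product of $p$ copies of a cycle $z$ is denoted by
$z^{\times p}$. On an abelian variety, $z*z'$ is the push-forward of $z\times z'$ along the addition map.
If $x$ is a section of an abelian scheme, $\cl x$ is the class of its image. The letter $p$ always denotes
a prime number, which may be the characteristic unless otherwise stated.

\section{Preliminaries}

\subsection{Specialisation of cycles}

Let $X$ be a scheme over a field $K$, let $T$ be the coordinate of $\PP^1_K$ and let $\lambda\in\{0,\infty\}$.
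If $V$ is an integral closed subscheme of $X_{K(T)}$, we write $[V](\lambda)$ for the cycle of the fibre over
$\lambda$ of the closure of $V$ in $X\times\PP^1$. By linearity we obtain homomorphisms $w\mapsto w(\lambda)$ from
$Z_d(X_{K(T)})$ to $Z_d(X)$.

\begin{lemma}\label{spec}
\begin{itemize}
\item[\rm(a)] Two cycles $z,z'$ on $X$ are rationally equivalent if and only if there is a cycle $w$ on
$X_{K(T)}$ with $w(0)=z$ and $w(\infty)=z'$.
\item[\rm(b)] At the level of cycles, $w\mapsto w(\lambda)$ commutes with proper push-forwards and with exterior
products. The cycle $w(\lambda)$ does not change if $w$ is replaced by its base change along $T\mapsto T^e$, $e\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite[Prop.~1.6]{Fulton}, $z$ and $z'$ are rationally equivalent if and only if $z-z'=w(0)-w(\infty)$ for some $w$.
Adding to $w$ the base change of $z-w(0)$, we get (a). The assertion on push-forwards follows from
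\cite[Prop.~1.4]{Fulton}, applied to the function $T$. If $V\subset X\times\PP^1$ is a pure-dimensional closed subscheme
which is flat over $\PP^1$, then $[V_{K(T)}](\lambda)=[V_\lambda]$ by \cite[Lemma 1.7.2]{Fulton}. This gives the other two assertions,
because flatness is preserved by fibre products and by base change.
\end{proof}

\subsection{Bloch's theorem with a denominator}

The next lemma is a standard consequence of Mukai's theorem and of the Riemann--Roch theorem without denominators.

\begin{lemma}\label{fourier}
Let $A$ be an abelian variety of dimension $g\ge1$ over a field. Then $(g-1)!\cdot I^{*(g+1)}=0$.
\end{lemma}

\begin{proof}
Let $\kappa:Z_0(A)\to K_0(A)$ send a closed point to the class of its structure sheaf. The Fourier--Mukai
transform induces an isomorphism $\Phi:K_0(A)\to K_0(A^\vee)$ which takes Pontryagin products to
tensor products (see \cite[Th.~2.2 and (3.7)]{Mukai}, and \cite[Th.~1.1]{Mukai2} for an arbitrary base).
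Hence $\Phi\circ\kappa$ is a ring homomorphism, and $\Phi(\kappa(z))$ has rank $\deg z$. Multiplication by an element of
rank zero lowers by one step the filtration of $K_0(A^\vee)$ by the dimension of the support. So if $z$ is a
product of $g+1$ zero-cycles of degree zero, then $\Phi(\kappa(z))=0$ and thus $\kappa(z)=0$. Finally,
$c_g(\kappa(z))=(-1)^{g-1}(g-1)!\,z$ in $\CH_0(A)$ for every zero-cycle $z$
(see \cite{Jouanolou} and \cite[Ex.~15.3.6]{Fulton}).
\end{proof}

\subsection{Rost's complexes and actions of $\mu_p$}\label{rost}

For a scheme $X$ over a field $k$, let $C_n(X)$ be the direct sum of the Milnor $K$-theory rings $K^M_*(k(x))$,
where $x$ runs through the points of $X$ of dimension $n$. These groups form a complex, whose differential $\partial$ lowers
both $n$ and the degree in Milnor $K$-theory by one. The part of degree $0$ of $C_n(X)$ is $Z_n(X)$, and in degree $1$
the map $\partial$ sends the symbol $\{f\}$ of a rational function on a subvariety to the divisor of $f$.
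We write $H(X)=\bigoplus_nH_n(X)$ for the homology of $C_*(X)/p$. The part of degree $0$ of $H_n(X)$ is thus $\CH_n(X)/p$.

The groups $H(X)$ admit proper push-forwards, flat pull-backs, exterior products and multiplication by units. They
are homotopy invariant, and a closed subscheme and its complement give rise to a long exact localisation sequence.
A line bundle has a first Chern class operator, which commutes with these operations and, up to sign, with
the boundary maps. This operator is additive in the line bundle, and the projective bundle theorem holds.
For all this, see \cite{Rost}, and also \cite[Chap.~IX]{EKM}, where the proofs apply unchanged modulo $p$.

For the rest of this subsection, we suppose that $k$ contains a primitive $p$-th root of unity and we identify
$G:=\Z/p$ with $\mu_p$. Fix $M\ge1$ and let $G$ act on $E:=\mathbb A^M_k\setminus\{0\}$ by homotheties. Put $L:=E/G$.
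If $X$ is a quasi-projective $k$-scheme with an action of $G$, put $X_G:=(X\times E)/G$. Let $t$ be the operator
on $H(X_G)$ given by the first Chern class of the line bundle attached to the standard character of $\mu_p$.
If the action on $X$ is trivial, then $X_G=X\times L$. The next two lemmata are well known.

\begin{lemma}\label{trivial}
For every $k$-scheme $X$ there are homomorphisms
$$\rho_j:H_{n+M-j}(X\times L)\to H_n(X)\qquad(0\le j<M)$$
with the following properties. They commute with proper push-forwards and with restriction to open subschemes of $X$.
We have $\rho_0(\xi\times[L])=\xi$ and $\rho_j(\xi\times[L])=0$ for $j>0$. We have $\rho_0(t\beta)=0$ and $\rho_j(t\beta)=\rho_{j-1}(\beta)$ for $j>0$.
\end{lemma}

\begin{proof}
The scheme $L$ is the complement of the zero-section in the line bundle $\cO(-p)$ over $\PP:=\PP^{M-1}$,
and $t$ comes, up to sign, from the hyperplane class. Since the first Chern class of $\cO(-p)$ acts as zero, localisation
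and homotopy invariance give an exact sequence
$$
0\to H(X\times\PP)\to H(X\times L)\to H(X\times\PP)\to0 .
$$
Let $x_1$ be a coordinate on $E$. The divisor of the function $x_1^p$ on $L$ is divisible by $p$, so its symbol
defines a class $u\in H(L)$. The boundary of $u$ is $[\PP]$, because $x_1^p$ vanishes to order one along the zero-section.
By the projective bundle theorem, every $\beta\in H(X\times L)$ can therefore be written uniquely as
$$
\beta=\sum_{0\le j<M}t^j\big(\xi_j\times[L]+\xi_j'\times u\big),\qquad \xi_j,\xi'_j\in H(X).
$$
Moreover $t^M=0$, since the $M$ coordinates have no common zero on $E$. We put $\rho_j(\beta):=\xi_j$.
\end{proof}

\begin{lemma}\label{free}
Suppose that $G$ acts freely on a quasi-projective $k$-scheme $U$. There is an integer $\nu$, independent
of $M$, such that $t^\nu=0$ on $H(U'_G)$ for every invariant open subscheme $U'\subset U$.
\end{lemma}

\begin{proof}
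The standard character defines a line bundle on $U/G$, whose pull-back to $U_G$ defines $t$. So $U$ is covered by
invariant open subschemes $U_1,\dots,U_\nu$, independent of $M$, over each of which this bundle is trivial.
If $\alpha\in H(U'_G)$, then $t\alpha$ vanishes over $U_1$ and hence is the push-forward of a class on $(U'\setminus U_1)_G$.
Now repeat the argument with $U_2,\dots,U_\nu$.
\end{proof}

\section{The proof}

\subsection{Zero-cycles}\label{zero}

In this subsection, $A$ is an abelian variety over a field $K$. We prove Theorem \ref{push} (a) for $d=0$, and then
Corollary \ref{bloch}. The Pontryagin product makes $Z_0(A)$ into a commutative ring without additive torsion,
and $[n]_*$ is an endomorphism of this ring.

\begin{lemma}\label{frob}
For every $z\in Z_0(A)$, we have $[p]_*z\equiv z^{*p}$ modulo $pZ_0(A)$.
\end{lemma}

\begin{proof}
Both sides are additive modulo $p$, so we may suppose that $z$ is a closed point $P$. Then $z^{*p}$ is the
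push-forward, along the sum map $\sigma:A^p\to A$, of the cycle of the finite scheme $P^p=\Spec K(P)^{\otimes p}$. The group $\Z/p$
permutes the factors cyclically and $\sigma$ is invariant. The points of $P^p$ which are not fixed form orbits of
$p$ elements and contribute a multiple of $p$. If a point $Q$ is fixed and the action on $K(Q)$ is not trivial, then
$p$ divides $[K(Q):K(\sigma(Q))]$, and $Q$ again contributes a multiple of $p$. If $Q$ is fixed and the action on $K(Q)$ is trivial,
then the $p$ embeddings of $K(P)$ in $K(Q)$ coincide and $Q$ is the diagonal point. Its multiplicity is $e^{p-1}$,
where $e$ is the inseparable degree of $K(P)$ over $K$. Hence
$$z^{*p}\equiv e^{p-1}[p]_*z \pmod p.$$
This proves the lemma if $p\nmid e$. If $p\mid e$, then $K$ has characteristic $p$ and $[p]$ factors through the relative
Frobenius morphism of $A$. The image of $P$ under the latter has residue field $K\cdot K(P)^p$, over which $K(P)$ is a non-trivial
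purely inseparable extension. So $[p]_*z$ and $z^{*p}$ are both divisible by $p$.
\end{proof}

We may therefore define a map $\delta:Z_0(A)\to Z_0(A)$ by
\begin{equation}\label{delta}
p\,\delta(z)=[p]_*z-z^{*p}.
\end{equation}

\begin{prop}\label{descends}
If $z$ and $z'$ are rationally equivalent, then so are $\delta(z)$ and $\delta(z')$.
\end{prop}

\begin{proof}
Choose $w\in Z_0(A_{K(T)})$ with $w(0)=z$ and $w(\infty)=z'$. The cycle $\delta(w)$ is defined, by Lemma \ref{frob} over the field $K(T)$.
By Lemma \ref{spec} (b), the two specialisation maps are ring homomorphisms which commute with $[p]_*$. Since $Z_0(A)$ has no
torsion, they commute with $\delta$. Thus $\delta(w)(0)=\delta(z)$ and $\delta(w)(\infty)=\delta(z')$, and we conclude by Lemma \ref{spec} (a).
\end{proof}

Let $z$ be a zero-cycle such that $pz$ is rationally equivalent to $0$. By \eqref{delta}, we have the equality of cycles
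$$
\delta(pz)=[p]_*z-p^{p-1}z^{*p}.
$$
The left-hand side is rationally equivalent to $\delta(0)=0$, by Proposition \ref{descends}. The last term is a multiple of $pz$ in the
ring $Z_0(A)$. We have thus shown, for $d=0$, that
\begin{equation}\label{primecase}
z\in\CH_d(A),\quad pz=0\quad\Longrightarrow\quad[p]_*z=0 .
\end{equation}
For any $d$, the validity of \eqref{primecase} for all $p$ implies Theorem \ref{push} (a), by induction on $m$. Indeed, if $m=pm'$ and $mz=0$, then
\eqref{primecase} applied to $m'z$ gives $m'[p]_*z=0$, whence $[m']_*[p]_*z=0$.

We now prove Corollary \ref{bloch}. The first assertion follows from Lemma \ref{fourier} and from the case $d=0$ of Theorem \ref{push} (a).
Next, let $\tau\in\CH_0(A)$ be killed by $p^a$, with $a\ge1$. By \eqref{primecase} we have $p^{a-1}[p]_*\tau=0$. Multiplying
\eqref{delta} by $p^{a-1}\tau$, we obtain
$$
p^{a-1}\tau^{*(p+1)}=\tau*p^{a-1}[p]_*\tau-p^a\tau*\delta(\tau)=0 .
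$$
By induction on $a$, it follows that $\tau^{*(p+1)^a}=0$. If $p^a$ divides $(g-1)!$, then $a\le(g-1)/(p-1)$, and so
$(p+1)^a\le3^{g-1}$ because $p+1\le 3^{p-1}$. For $z\in I$, the class $z^{*(g+1)}$ is killed by $(g-1)!$. It is the sum of its primary
components, and the product of two distinct components is zero. Its $3^{g-1}$-th power therefore vanishes, which is the second assertion.

Finally, if $K$ is finitely generated, then $A(K)$ has finitely many generators $x_i$, by the theorem of Mordell--Weil and N\'eron.
The homomorphism from the group ring $\Z[A(K)]$ to $\CH_0(A)$ kills a power of each element $x_i-1$. Its image is thus a finitely
generated abelian group.

\begin{remark}
Once Proposition \ref{descends} is known, the manipulations of torsion elements above are classical.
For \eqref{primecase} in an arbitrary $\delta$-ring, see \cite[Lemma 2.28]{BS}. The nilpotence of the torsion
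elements of a $\lambda$-ring is due to Segal; see \cite{Clauwens}.
\end{remark}

\subsection{Cycles of positive dimension}

We now prove Theorem \ref{push} (a) and (b) for $d>0$. Both follow from the next proposition, which will be
used once more in Subsection \ref{sharp}.

\begin{prop}\label{local}
Let $k$ be a field containing a primitive $p$-th root of unity. Let $B$ be an integral quasi-projective $k$-scheme with function field $F$
and let $\cA\to B$ be a projective abelian scheme. Let $w\in Z_d(\cA_F)$, with $d>0$, be a cycle whose components are geometrically
reduced over $F$. Let $a$ be either $1\in K^M_0(F)$, or an element of $K_1^M(F)$ such that the cycle $\partial(a\cdot w^{\times p})$ on
the $p$-fold fibre product $\cA^p$ of $\cA$ over $B$ is divisible by $p$. Then $a\cdot w$ defines a class in $H(\cA)$, and
$[p]_*(a\cdot w)=0$ in $H(\cA)$.
\end{prop}

Here a cycle on the generic fibre is viewed as an element of Rost's complex of the total space.

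\begin{proof}
Write $w=\sum_l n_l[Z_l]$ with distinct $Z_l$. Put $n:=\dim B+d$ and $h:=(p-1)d$. Let $Y\subset\cA$ be the reduced union of the
closures of the $Z_l$; it has pure dimension $n$. Let $W\subset\cA^p$ be the $p$-fold fibre product of $Y$ over $B$, on which
$G=\Z/p$ acts by cyclic permutation. Let $i:Y\to W$ be the diagonal. The action is free on $U:=W\setminus i(Y)$. Choose $\nu\ge h$ as in Lemma
\ref{free}, and take $M:=2\nu+1$ in the constructions of Subsection \ref{rost}.

The closure of $w^{\times p}$ is an invariant cycle of dimension $n+h$ on $W$. Its product with $E$ is the pull-back of a unique cycle on $W_G$,
whose components dominate $B$. Multiplying this cycle by $a$, we obtain an element of $C_{n+h+M}(W_G)$. Its differential vanishes modulo $p$.
This is clear if $a=1$. Otherwise the differential is a cycle, and we may test its divisibility by $p$ on the \'etale cover $W\times E$, where
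it holds by hypothesis. We have thus defined a class
$$\alpha\in H_{n+h+M}(W_G).$$
The class $t^\nu\alpha$ vanishes on $U_G$. Hence there is a class $\beta\in H_{n+h+M-\nu}(Y\times L)$ with
\begin{equation}\label{conc}
t^\nu\alpha=i_*\beta .
\end{equation}
Since $Y$ has dimension $n$, the group $H_n(Y)$ is a subgroup of $C_n(Y)/p$. We claim that
\begin{equation}\label{lead}
\rho_{\nu-h}(\beta)=\pm\,a\cdot w\qquad\text{in }C_n(Y)/p .
\end{equation}

Let $y_l$ be the generic point of $Z_l$. The scheme $Y_F$ is smooth over $F$ at $y_l$, so the local ring of $W$ at $i(y_l)$ is regular of dimension $h$.
Its cotangent space is the kernel of the sum map $\Omega^{\oplus p}\to\Omega$, where $\Omega:=\Omega_{k(y_l)/F}$ has dimension $d$ over $k(y_l)$. Each
non-trivial character of $G$ occurs $d$ times in this kernel. As $p$ is invertible in $k$, we may lift a basis of eigenvectors to a regular system of
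parameters $s_1,\dots,s_h$ consisting of eigenvectors. Choose pairwise disjoint invariant open neighbourhoods $W_l$ of the points $i(y_l)$, so small that
the following conditions hold on $W_l$:
\begin{itemize}
\item the $s_j$ are regular functions, and $a$ is $1$ or the symbol of a unit;
\item for $0\le j\le h$, the subscheme $s_1=\dots=s_j=0$ is integral and has codimension $j$;
\item for $j=h$, this subscheme is $i(Y)\cap W_l$.
\end{itemize}
The restriction to $W_l$ of the closure of $w^{\times p}$ is $n_l^p[W_l]$, which is congruent to $n_l[W_l]$ modulo $p$. On $(W_l)_G$, the function $s_j$ is a section of a line bundle with first
Chern class $e_jt$, where the $e_j$ run $d$ times through $\F_p^\times$. The product of the $e_j$ is $(-1)^d$. Let $W^\circ$ be the union of the $W_l$ and let
$Y^\circ:=i^{-1}(W^\circ)$. Intersecting successively with the divisors of $s_1,\dots,s_h$, we find
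$$
t^h\alpha=\pm\, i_*\big((a\cdot w)\times[L]\big)\qquad\text{in }H(W_G^\circ),
$$
with a sign which does not depend on $l$. By \eqref{conc}, the class
$$\beta\mp t^{\nu-h}\big((a\cdot w)\times[L]\big)\in H(Y^\circ\times L)$$
lies in the kernel of $i_*$. It is therefore the boundary of a class on $(U\cap W^\circ)_G$, and so it is killed by $t^\nu$, by Lemma \ref{free}.
Multiplying it by $t^\nu$ and applying $\rho_{2\nu-h}$, we obtain \eqref{lead} on $Y^\circ$. As $Y^\circ$ contains all the generic points of $Y$, the claim
follows. In particular $a\cdot w$ lies in $H_n(Y)$.

The sum map $\sigma:W\to\cA$ is proper and invariant, and $\sigma\circ i$ is the restriction of $[p]$ to $Y$. It induces a proper morphism
$\sigma_G:W_G\to\cA\times L$. We push \eqref{conc} forward along $\sigma_G$ and apply $\rho_{\nu-h}$. By \eqref{lead}, this gives
$$
\pm\,[p]_*(a\cdot w)=\rho_{\nu-h}\big(t^\nu\,\sigma_{G*}\alpha\big).
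$$
The right-hand side vanishes by Lemma \ref{trivial}, because $h>0$.
\end{proof}

Let now $A$ be an abelian variety over a field $K$ and let $d>0$. To prove Theorem \ref{push} (a) and (b), it is enough to show for every prime $p$ that
$[p]_*$ vanishes on $\CH_d(A)/p$ and that \eqref{primecase} holds.

Suppose first that $K$ has characteristic $p$. Then $[p]$ factors through the relative Frobenius morphism $A\to A^{(p)}$. The push-forward of a $d$-cycle
$z$ along this morphism is $p^dz^{(p)}$, where $z^{(p)}$ is the base change of $z$ along the Frobenius endomorphism of $K$. Indeed, this equality of cycles can be checked over
an algebraic closure of $K$, where it says that the relative Frobenius morphism of a $d$-dimensional variety has degree $p^d$. Both assertions follow.

Suppose next that $p$ is invertible in $K$. The perfect closure of $K(\mu_p)$ is a union of finite extensions of $K$ of degree prime to $p$.
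Base change to it is thus injective on $\CH_d(A)/p$ and on the $p$-torsion of $\CH_d(A)$. So we may suppose that $K$ is perfect and contains $\mu_p$.
Proposition \ref{local}, with $B=\Spec K$ and $a=1$, then shows that $[p]_*$ vanishes on $\CH_d(A)/p$.

It remains to prove \eqref{primecase}. Let $z$ be a $d$-cycle such that $pz$ is rationally equivalent to $0$. By Lemma \ref{spec} (a), there is a cycle $w$ on $A_{K(T)}$ with
$w(0)=pz$ and $w(\infty)=0$. We may suppose that the components of $w$ are geometrically reduced. This is automatic in characteristic $0$. In characteristic $\ell>0$,
it holds after the base change $T\mapsto T^{\ell^e}$ for some $e$, because the union of the fields $K(T^{1/\ell^e})$ is perfect; this base change does not affect $w(0)$ and $w(\infty)$.
By Lemma \ref{spec} (b), we have
$$
\partial(\{T\}\cdot w^{\times p})=w(0)^{\times p}\times\{0\}-w(\infty)^{\times p}\times\{\infty\}=p^p\,z^{\times p}\times\{0\}
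$$
on $A^p\times\PP^1$. So Proposition \ref{local} applies with $B=\PP^1$, $\cA=A\times\PP^1$ and $a=\{T\}$. It provides elements $\xi$ and $\zeta$ of $C_*(A\times\PP^1)$,
of degrees $2$ and $1$ respectively, such that
$$
[p]_*(\{T\}\cdot w)=\partial\xi+p\,\zeta .
$$
Applying $\partial$, we get the equality of cycles $p\,([p]_*z)\times\{0\}=p\,\partial\zeta$. We may cancel $p$ and then project to $A$. This shows that $[p]_*z$ is rationally
equivalent to $0$, and completes the proof of Theorem \ref{push} (a) and (b).

\begin{remark}
Localising a cyclic power at the diagonal is a known technique. It underlies Nori's proof of the Adams--Riemann--Roch theorem
\cite{Nori}, and it is closely related to Brosnan's construction of the Steenrod operations \cite{Brosnan}. The idea of extracting divisibilities from the
negative powers of $t$ goes back to the fixed point theorems of Conner and Floyd, and is the basis of Vishik's symmetric operations \cite{Vishik}.
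\end{remark}

\subsection{The identity $\Gamma_n=\sum_j\binom nj\gamma_j$}

We return to the abelian scheme $\pi:\cA\to S$ of the introduction, and prove Theorem \ref{main} (a) and (b) and Corollary \ref{filt}.
The group ring $\Z[\cA(S)]$ acts on $\CH^*(\cA)$ through push-forward along translations. For every point $s$ of $S$, closed or not, there is a ring
homomorphism $\Z[\cA(S)]\to\CH_0(\cA_s)$ which sends a section $x$ to $\cl{x_s}$. Let $J$ be the intersection of the kernels of these homomorphisms.
The next lemma is proved by a familiar argument on supports; compare \cite[Lemma 2.7]{BZ}.

\begin{lemma}\label{spread}
For every $q\ge0$, the ideal $J^{q+1}$ acts as zero on $\CH^q(\cA)$.
\end{lemma}

\begin{proof}
Let $D^j\subset\CH^q(\cA)$ be generated by the classes of the integral closed subschemes $Z$ of codimension $q$ such that $\pi(Z)$ has codimension at least $j$ in $S$.
We have $D^0=\CH^q(\cA)$, and $D^{q+1}=0$ since $\pi$ is flat. Consider such a $Z$, let $B:=\pi(Z)$ and let $s$ be the generic point of $B$. For $f\in J$, the cycle $f\cdot[Z]$ is supported on
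$\cA_B$. Its restriction to $\cA_s$ is the Pontryagin product of $[Z_s]$ with a zero-cycle which is rationally equivalent to $0$. Hence $f\cdot[Z]$ is rationally equivalent
on $\cA_B$ to a cycle lying over a proper closed subset of $B$. This shows that $J\cdot D^j\subset D^{j+1}$.
\end{proof}

Let $x\in\cA(S)$ and write $X$ for the corresponding element of $\Z[\cA(S)]$. By Corollary \ref{bloch}, applied to the classes $\cl{x_s}-\cl0$,
the elements $(X-1)^{3^{g-1}(g+1)}$ and $(X^{(g-1)!}-1)^{g+1}$ lie in $J$. By Lemma \ref{spread}, translation by $x$ thus acts unipotently on every $\CH^q(\cA)$, and
\begin{equation}\label{unip}
(X-1)^{N(g)}=0\qquad\text{and}\qquad\big(X^{(g-1)!}-1\big)^{(g+1)^2}=0\qquad\text{on }\CH^g(\cA).
\end{equation}

We apply this to the abelian scheme ${\rm pr}_1:\cA\times_S\cA\to\cA$ and to the diagonal section $x$. Then $\Gamma_n=X^n\cdot\Gamma_0$. Put $\gamma_j:=(X-1)^j\cdot\Gamma_0$.
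For every $n\in\Z$ we have
$$
X^n\equiv\sum_{0\le j<N(g)}\binom nj(X-1)^j\quad\text{modulo }(X-1)^{N(g)}
$$
in $\Z[X,X^{-1}]$. So the first identity in \eqref{unip} gives Theorem \ref{main} (a).

If $n\equiv n'$ modulo $m\,c(g)$, write $n-n'=(g-1)!\,e$, where $e$ is divisible by $m\cdot\lcm(1,\dots,g(g+2))$. The second identity in \eqref{unip} gives
$$
\Gamma_n-\Gamma_{n'}=\sum_{j=1}^{g(g+2)}\binom ej\big(X^{(g-1)!}-1\big)^j\cdot\Gamma_{n'} .
$$
Each coefficient $\binom ej=\frac ej\binom{e-1}{j-1}$ is divisible by $m$. This proves Theorem \ref{main} (b).

We turn to Corollary \ref{filt}. A class $\gamma\in\CH^g(\cA\times_S\cA)$ acts on $\CH^*(\cA)$ by $\gamma^*z:={\rm pr}_{1*}(\gamma\cdot{\rm pr}_2^*z)$, and $\Gamma_n^*=[n]^*$. Let $\Fil^j$ be the
sum of the images of the operators $\gamma_l^*$ for $l\ge j$. Then $\Fil^{N(g)}=0$, and $\Fil^0=\CH^*(\cA)$ because $\Gamma_1=\gamma_0+\gamma_1$. As $[n]^*[n']^*=[nn']^*$, we have
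$$
[n]^*\circ\gamma_j^*=\big((X^n-1)^j\cdot\Gamma_0\big)^*.
$$
Since $(X^n-1)^j\equiv n^j(X-1)^j$ modulo $(X-1)^{j+1}$, the right-hand side is the sum of $n^j\gamma_j^*$ and of an integral combination of the $\gamma_l^*$ with $l>j$. This proves the first
assertion. By Theorem \ref{main} (b), there is a class $\gamma$ such that $[m\,c(g)]^*=\pi^*\epsilon^*+m\gamma^*$, and this proves the second one.

\subsection{Sharpness}\label{sharp}

It remains to prove Theorem \ref{main} (c) and Theorem \ref{push} (c). We work over $\C$. Let $V:=(\Z/p)^r$ and $g:=p^r-1$. Choose an elliptic curve $C$ and
let $A_0$ be the kernel of the sum map $C^V\to C$. This is an abelian variety isomorphic to $C^g$, on which $V$ acts by permuting the coordinates. The representation of $V$ on its Lie algebra is the sum of
the $g$ non-trivial characters of $V$.

Take $M>g$ in the definition of $E$ and $L$ in Subsection \ref{rost}. The group $V$ acts freely on $E^r$. We put
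$$
S:=E^r/V=L^r,\qquad\cA:=(A_0\times E^r)/V .
$$
Then $\cA\to S$ is a projective abelian scheme of relative dimension $g$. Let $t_1,\dots,t_r\in\CH^1(S)$ be the classes $t$ of the $r$ factors. By the self-intersection formula,
$\epsilon^*\cl0$ is the top Chern class of the Lie algebra of $\cA$. Hence
\begin{equation}\label{euler}
\epsilon^*\cl0=\prod_{0\ne(e_1,\dots,e_r)\in\F_p^r}(e_1t_1+\dots+e_rt_r)\ \ne\ 0\qquad\text{in }\CH^g(S)/p .
\end{equation}
Indeed, by repeated use of Lemma \ref{trivial}, the monomials of degree $g$ in $t_1,\dots,t_r$ are linearly independent over $\F_p$.

Let $P\in C(\C)$ have order $p^r$. The point $(P,\dots,P)$ lies in $A_0$ and is fixed by $V$. It defines a section $x$ of $\cA$ which has order $p^r$ in every fibre.
If $p^r\nmid n$, the section $nx$ does not meet the zero-section, so that $x^*[n]^*\cl0=(nx)^*\cl0=0$. On the other hand, $x^*[0]^*\cl0=\epsilon^*\cl0$ is not divisible by $p$, by \eqref{euler}.
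This proves Theorem \ref{main} (c).

Now take $r:=s+2$, let $K:=\C(S)$, and let $z:=\cl{x_K}-\cl0\in\CH_0(\cA_K)$. Suppose that $[p^s]_*z$ is divisible by $p$. Then in $\CH^g(\cA)/p$, the class $\cl{p^sx}-\cl0$ is a combination of
classes of integral closed subschemes $Z$ which have dimension $\dim S$ and do not dominate $S$. The generic fibre of such a $Z$ over $B:=\pi(Z)$ has positive dimension. Proposition \ref{local}, applied to $\cA_B\to B$ with $a=1$,
shows that $[p]_*[Z]$ is divisible by $p$. Therefore $\cl{p^{r-1}x}=\cl0$ in $\CH^g(\cA)/p$. Since $\epsilon^*\cl{p^{r-1}x}=0$, this contradicts \eqref{euler}, and Theorem \ref{push} (c) follows.

\begin{remark}
The use of abelian varieties with finite groups of automorphisms to detect the top Chern class of the Lie algebra is taken from
Ekedahl and van der Geer \cite{EvdG}.
\end{remark}

\begin{remark}
We do not claim that $N(g)$ and $c(g)$ are the smallest possible constants. Corollary \ref{bloch} shows that the elements of $I$ are nilpotent with a bounded exponent, and that a power
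of $I$ is killed by an isogeny. It does not decide whether the ideal $I$ itself is nilpotent over every field.
\end{remark}

\end{document}
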